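\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\def\Pr{{\mathbf P}}
\def\Ex{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}

\begin{document}
\title{Fractional colorings of degenerate graphs\\ without large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $K_r$-free $d$-degenerate graph has fractional chromatic
number at most $(4+o(1))d/\ln^{(r-2)}d$, where $\ln^{(s)}$ is the $s$ times
iterated logarithm. For every $r\ge 3$, this is optimal up to the factor
$4+o(1)$. We also disprove the conjecture of Martinsson and Steiner that for
triangle-free graphs the constant $4$ can be replaced by $1$.
\end{abstract}

\section{Introduction}
\label{sect-intro}

A graph is {\em $d$-degenerate} if its vertices can be ordered so that each of
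them has at most $d$ earlier neighbors, and it is {\em $K_r$-free} if it has no
clique on $r$ vertices. The {\em fractional chromatic number} $\chi_f(G)$ of a
graph $G$ is the least value of $1/q$ for which some random independent set of
$G$ contains each vertex with probability at least $q$. We write $f_r(d)$ for
the supremum of $\chi_f(G)$ over all finite $K_r$-free $d$-degenerate graphs
$G$. Finally, $\ln^{(0)}x=x$ and $\ln^{(s+1)}x=\ln\ln^{(s)}x$.

Greedy coloring gives $f_r(d)\le d+1$. For the ordinary chromatic number,
Zykov's triangle-free graphs~\cite{bib-zykov} show that forbidding a clique does
not improve this bound. The main result of this paper determines how much is
gained in the fractional setting: for every $r\ge 3$,
\begin{equation}
\label{eq-main}
(1-o(1))\frac{d}{\ln^{(r-2)}d}\;\le\; f_r(d)\;\le\;(4+o(1))\frac{d}{\ln^{(r-2)}d}\;.
\end{equation}
Our contribution to (\ref{eq-main}) is the upper bound for $r\ge4$. Our second
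result is that the lower bound in (\ref{eq-main}) is not asymptotically tight
for $r=3$. We next review the earlier work on these two questions.

\subsection{Triangle-free graphs}

Molloy~\cite{bib-molloy} proved that triangle-free graphs with maximum degree
$d$ have chromatic number at most $(1+o(1))d/\ln d$, which matches Shearer's
bound~\cite{bib-shearer} on the independence number. Harris~\cite{bib-harris}
conjectured that $f_3(d)=O(d/\ln d)$. Martinsson~\cite{bib-martinsson} proved
this with the constant $4+o(1)$, which is the case $r=3$ of the upper bound in
(\ref{eq-main}).

Martinsson and Steiner~\cite{bib-ms} conjectured that
$f_3(d)=(1+o(1))d/\ln d$. Allen, Dhawan and Noel~\cite{bib-adn} proved the
conjectured upper bound for graphs of girth at least five, and they obtained the
matching lower bound with graphs of arbitrarily large girth. We show that the
conjecture fails when $4$-cycles are allowed. So the optimal constant for
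degenerate graphs is larger for girth four than for girth five.

\subsection{Larger cliques}

For $K_r$-free graphs with maximum degree $d$, Johansson~\cite{bib-johansson}
bounded the chromatic number by $O(d\ln\ln d/\ln d)$, and a recent
preprint~\cite{bib-openai} removes the factor $\ln\ln d$. Martinsson and
Steiner~\cite{bib-ms} raised the corresponding question for the fractional
chromatic number of degenerate graphs. Brada\v c, Fox, Steiner, Sudakov and
Zhang~\cite{bib-bfssz} showed that Harris' bound does not extend to $r\ge4$, by
a construction giving $f_r(d)=\Omega(d/\ln^{(r-2)}d)$. In the other direction,
Dhawan~\cite{bib-dhawan} extended Martinsson's theorem to graphs whose
neighborhoods have bounded chromatic number. This does not cover $K_4$-free
graphs, where neighborhoods can be arbitrary triangle-free graphs. To the best
of our knowledge, it has been open for every $r\ge4$ even whether $f_r(d)=o(d)$.

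\section{Structure of the proof}

In outline, our proof resembles the approach that Kardo\v s, Kr\'al' and Volec~\cite{bib-kkv} used for
cubic graphs of large girth. They obtain a fractional coloring from a randomized
procedure that gives the same guarantee to every vertex. An independence lemma
for adjacent surviving vertices reduces the analysis of the procedure to
recurrences for a few numbers. Their lemma relies on the graph being locally a
tree, while our graphs can be locally dense. For our procedure,
a one-sided analogue of the lemma holds in every graph: the chances of
two adjacent vertices are never positively correlated. This yields recurrences
for two numbers, and solving them gives our main result.

\begin{theorem}
\label{thm-upper}
For every $\eps>0$, there exists $t_0$ such that the following holds for all
integers $r\ge3$ and $d$ with $\ln^{(r-2)}d\ge t_0$. Every $K_r$-free
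$d$-degenerate graph has a random independent set that contains each vertex with
probability at least
$$\frac{\ln^{(r-2)}d}{(4+\eps)d}\;.$$
\end{theorem}

The procedure is described in Section~\ref{sect-procedure} and analyzed in
Section~\ref{sect-analysis}. Two of its ingredients are borrowed. Processing the
vertices in the degeneracy order with weights that form martingales is the idea
of Martinsson~\cite{bib-martinsson}. Moving the weight of a neighborhood to a
random independent subset of it goes back to Johansson~\cite{bib-johansson},
see also~\cite{bib-bgg,bib-dhawan}. The new point is that we do not color the
whole neighborhood. We color only those neighbors that could complete a largest
clique with the few vertices selected so far, and these cliques themselves
provide the coloring. One run of the procedure then lowers the clique number by
one, and it replaces the degeneracy by roughly its logarithm. A similar loss of
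one logarithm per step appears in the on-line coloring algorithm of Lov\'asz,
Saks and Trotter~\cite{bib-lst}.

Section~\ref{sect-lower} contains two lower bounds, both based on a single
construction. The order of magnitude in the first one is due
to~\cite{bib-bfssz}. We include a proof since it is short, and since we want the
leading constant and uniformity in $r$. The second one disproves the conjecture
of Martinsson and Steiner.

\begin{theorem}
\label{thm-lower}
For every $\eps>0$, there exists $t_0$ such that for all integers $r\ge3$ and $d$
with $\ln^{(r-2)}d\ge t_0$, some $K_r$-free $d$-degenerate graph has fractional
chromatic number at least $(1-\eps)d/\ln^{(r-2)}d$.
\end{theorem}

\begin{theorem}
\label{thm-triangle}
There exists $c>1$ such that $f_3(d)\ge cd/\ln d$ for all sufficiently large $d$.
\end{theorem}

Theorems~\ref{thm-upper} and~\ref{thm-lower} give (\ref{eq-main}). In
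particular, we have the following.

\begin{corollary}
For every fixed $r\ge3$, we have $f_r(d)=\Theta(d/\ln^{(r-2)}d)$.
\end{corollary}

\section{Description of the randomized procedure}
\label{sect-procedure}

All graphs from now on have linearly ordered vertices. We write $L(x)$ for the
set of neighbors of a vertex $x$ that precede $x$.

The input of the procedure is an integer $\omega\ge2$ and a graph $G$ with
vertices $1,\ldots,n$ and with clique number at most $\omega$. No bound on the
degrees is assumed. The procedure has three parameters: a positive integer $M$
and reals $w>0$ and $\alpha\in(0,1)$. We set
$$\Lambda=M^{\omega-2}\qquad\mbox{and}\qquad B=\frac{\Lambda}{1-\alpha}\;,$$
and we require that
\begin{equation}
\label{eq-cap}
wB^M\le1\;.
\end{equation}

Each vertex has a {\em weight}, which is initially $w$. Some vertices will become
{\em active}, and some of the active vertices will become {\em red}. The vertex
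$u$ is processed in the $u$-th round. If more than $M$ vertices of $L(u)$ are
active, then $u$ does not become active. Otherwise, $u$ becomes active with
probability equal to its current weight. If $u$ does not become active, the round
ends with no change.

Suppose that $u$ becomes active. List, in the lexicographic order, all cliques of
size $\omega-2$ formed by red vertices of $L(u)$. There are at most $\Lambda$ of
them; if $\omega=2$, the list consists of the empty clique. A neighbor $x>u$ of
$u$ is {\em threatened} if it is adjacent to all vertices of some listed clique.
The {\em class} of $x$ is then the position of the first such clique in the list.
We now make one of the following $\Lambda+1$ random choices.
\begin{itemize}
\item With probability $\alpha$, the vertex $u$ becomes red and the weights of all
threatened vertices are set to zero.
\item For each $j\in\{1,\ldots,\Lambda\}$, with probability $(1-\alpha)/\Lambda$,
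the vertex $u$ does not become red, the weights of the threatened vertices of
class $j$ are multiplied by $B$, and the weights of the other threatened vertices
are set to zero.
\end{itemize}
Vertices that are not threatened keep their weights. The output is the set $R$ of
the red vertices after $n$ rounds.

The weight of a vertex $x$ changes only in rounds in which a vertex of $L(x)$
becomes active, and each time it grows by a factor of at most $B$. Hence,
(\ref{eq-cap}) guarantees that every weight used as a probability is at most one.

\section{Analysis of the procedure}
\label{sect-analysis}

Let $W_u(x)$ be the weight of $x$ after $u$ rounds, and let $W(x)=W_{x-1}(x)$ be
its weight at the time when it is processed. Let $A$ be the set of all vertices
that become active.

Condition on the first $u-1$ rounds and on the event that $u$ becomes active. The
weight of a threatened vertex is multiplied by $B$ with probability $1/B$ and by
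zero otherwise. So the factor applied to the weight of any vertex has conditional
expectation one. In particular, $(W_u(x))_{u<x}$ is a martingale and
$\Ex W(x)=w$.

\subsection{Correlation lemma}

The next lemma is a one-sided analogue of the independence lemma of~\cite{bib-kkv}. Its
second part says that biasing the procedure by the weight of a vertex does not
make its neighbors active with probability larger than $w$.

\begin{lemma}[Correlation Lemma]
\label{lm-corr}
If $x$ is a vertex and $y\in L(x)$, then
$$\Ex\bigl[W_{y-1}(x)W_{y-1}(y)\bigr]\le w^2\qquad\mbox{and}\qquad
\Ex\bigl[W(x)\one_{y\in A}\bigr]\le w^2\;.$$
\end{lemma}

\begin{proof}
Consider a round $u<y$, and condition on the earlier rounds and on the event that
$u$ becomes active. If at most one of $x$ and $y$ is threatened, then the product
of their weights is multiplied by a factor with expectation one. Suppose that both
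are threatened. If they had the same class, then the corresponding listed clique
together with $u$, $y$ and $x$ would form a clique of size $\omega+1$. So their
classes differ, and the product of their weights becomes zero. Nothing changes
when $u$ does not become active. Hence, $(W_u(x)W_u(y))_{u<y}$ is a
supermartingale, which gives the first inequality.

The event $y\in A$ is determined by the first $y$ rounds, and its probability
given the first $y-1$ rounds is at most $W_{y-1}(y)$. Given these $y-1$ rounds and
$y\in A$, the expectation of $W_y(x)$ is $W_{y-1}(x)$. Therefore,
$$\Ex\bigl[W(x)\one_{y\in A}\bigr]=\Ex\bigl[W_y(x)\one_{y\in A}\bigr]
\le\Ex\bigl[W_{y-1}(x)W_{y-1}(y)\bigr]\le w^2\;.\qedhere$$
\end{proof}

\begin{lemma}
\label{lm-run}
The set $R$ contains no clique of size $\omega$, and every vertex $x$ satisfies
$$\Pr[x\in R]\ge\alpha\Bigl(w-\frac{w^2|L(x)|}{M}\Bigr)\qquad\mbox{and}\qquad
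\Ex\bigl[\one_{x\in R}\,|R\cap L(x)|\bigr]\le\alpha w^2|L(x)|\;.$$
\end{lemma}

\begin{proof}
Suppose that $R$ contains a clique of size $\omega$, and let $u<x$ be its last two
vertices. The other $\omega-2$ vertices form a clique listed in the $u$-th round.
So $x$ was threatened when $u$ became red, and its weight has been zero since
then. This contradicts $x\in R$.

Let $a(x)=|A\cap L(x)|$. By Lemma~\ref{lm-corr}, we have
$\Ex[W(x)a(x)]\le w^2|L(x)|$. Given the first $x-1$ rounds, the vertex $x$ becomes
red with probability $\alpha W(x)\one_{a(x)\le M}$. The first inequality now
follows from $\one_{a(x)\le M}\ge1-a(x)/M$, and the second one from
$|R\cap L(x)|\le a(x)$.
\end{proof}

\subsection{Recurrence relations}

Both estimates in Lemma~\ref{lm-run} are linear in $|L(x)|$. When the procedure is
run on its own output, it is thus enough to control the degrees in expectation. We
call a random set $J$ of vertices of $G$ an {\em $(\omega,q,D)$-sample} if $G[J]$
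always has clique number at most $\omega$ and every vertex $x$ of $G$ satisfies
$$\Pr[x\in J]\ge q\qquad\mbox{and}\qquad
\Ex\bigl[\one_{x\in J}\,|J\cap L(x)|\bigr]\le qD\;.$$
A $(1,q,D)$-sample is a random independent set.

\begin{lemma}
\label{lm-rec}
Let $\omega\ge2$ and $M\ge1$ be integers, and let $q,D>0$ and
$\alpha,\theta\in(0,1)$. Suppose that
\begin{equation}
\label{eq-cond}
\frac{\theta M}{D}\left(\frac{M^{\omega-2}}{1-\alpha}\right)^M\le1\;.
\end{equation}
If $G$ has an $(\omega,q,D)$-sample, then it has an $(\omega-1,q',D')$-sample with
$$q'=\alpha\theta(1-\theta)M\,\frac qD\qquad\mbox{and}\qquad
D'=\frac{\theta M}{1-\theta}\;.$$
In particular, $q'/D'=\alpha(1-\theta)^2q/D$.
\end{lemma}

\begin{proof}
Draw an $(\omega,q,D)$-sample $J$ and run the procedure on $G[J]$ with
$w=\theta M/D$. The requirement (\ref{eq-cap}) is exactly (\ref{eq-cond}). We apply
Lemma~\ref{lm-run} and average over $J$ to get
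$$\Pr[x\in R]\ge\alpha\Bigl(wq-\frac{w^2qD}{M}\Bigr)=\alpha wq(1-\theta)=q'$$
and $\Ex\bigl[\one_{x\in R}\,|R\cap L(x)|\bigr]\le\alpha w^2qD=q'D'$.
\end{proof}

\subsection{Solving the recurrences}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Let $s=r-2$, $\ell_j=\ln^{(j)}d$ and $t=\ell_s$. We assume that $t$ is large. All
terms $o(1)$ in this proof tend to zero as $t\to\infty$, uniformly in $r$. Since
$e^x\ge x+1$ and $e^x\ge2x$, we have
\begin{equation}
\label{eq-ell}
\ell_j\ge t+s-j\quad\mbox{for $0\le j\le s$,}\qquad\mbox{and}\qquad
\sum_{j=0}^s\frac1{\ell_j}\le\frac2t\;.
\end{equation}

Order the vertices so that $|L(x)|\le d$ for all $x$. The whole vertex set is then
an $(s+1,q_0,D_0)$-sample with $q_0=1$ and $D_0=d$. For $i=0,\ldots,s-2$, we turn
an $(s+1-i,q_i,D_i)$-sample into an $(s-i,q_{i+1},D_{i+1})$-sample by
Lemma~\ref{lm-rec} with
$$\theta_i=1-\alpha_i=\frac1{\ell_{i+2}}\qquad\mbox{and}\qquad
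M_i=\left\lfloor\frac{\ell_{i+1}}{\ell_{i+2}^3}\right\rfloor\;.$$
This choice gives $D_{i+1}\ge\ell_{i+1}/(2\ell_{i+2}^4)$. Since $D_0=\ell_0$, it
follows that
\begin{equation}
\label{eq-D}
\ln D_i\ge(1-o(1))\,\ell_{i+1}\qquad\mbox{for $0\le i\le s-1$.}
\end{equation}
We need to verify (\ref{eq-cond}). By (\ref{eq-ell}), we have $s-i\le\ell_{i+2}$,
and so
$$\ln\frac{M_i^{s-1-i}}{1-\alpha_i}\le(s-i)\ln\ell_{i+1}\le\ell_{i+2}^2\;.$$
By (\ref{eq-D}), the logarithm of the left side of (\ref{eq-cond}) is thus at most
$\ell_{i+2}-\ell_{i+1}/2+\ell_{i+1}/\ell_{i+2}$. This is negative for large $t$
because $\ell_{i+1}=e^{\ell_{i+2}}$ and $\ell_{i+2}\ge t$.

After these $s-1$ steps (there are none if $r=3$), we have a $(2,q,D)$-sample with
$\ln D\ge(1-o(1))t$ and
$$\frac qD=\frac1d\prod_{i=0}^{s-2}(1-\theta_i)^3\ge\frac{1-6/t}{d}\;.$$
Fix a small $\eta>0$ and apply Lemma~\ref{lm-rec} once more with $\omega=2$,
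$\theta=1/2$, $\alpha=\eta$ and $M=\lfloor(1-\eta)^2\ln D/\eta\rfloor$. We have
$(1-\eta)^{-M}\le e^{M\eta/(1-\eta)}\le D^{1-\eta}$, so (\ref{eq-cond}) holds for
large $D$. The result is a random independent set that contains each vertex with
probability at least
$$\frac{\eta M}{4}\cdot\frac qD\ge\bigl((1-\eta)^2-o(1)\bigr)\frac{t}{4d}\;.$$
It remains to choose $\eta$ small enough in terms of $\eps$, and then $t_0$ large
enough.
\end{proof}

\section{Graphs with large fractional chromatic number}
\label{sect-lower}

A {\em pool} is a probability measure on the vertices of a graph. If a pool $T$
satisfies $T(I)\le\gamma$ for every independent set $I$, then the fractional
chromatic number is at least $1/\gamma$. We write $x_+=\max\{x,0\}$, and we read
$(\ln0)_+$ as zero.

\subsection{Towers}

The construction below is a weighted relative of Zykov's
construction~\cite{bib-zykov}; other iterated constructions for the present problem
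appear in~\cite{bib-adn,bib-bfssz}. Fix an integer $d\ge2$ and put $m=d^6$. We are
given the following.
\begin{itemize}
\item A possibly empty graph $G$ in which each vertex has at most $d$ earlier
neighbors.
\item A random variable $\xi$ with finitely many values, called the {\em label},
and an independent set $N=N(\xi)$ of $G$ such that $\Pr[v\in N]\le d/m$ for every
vertex $v$.
\item A graph $H$, called the {\em cell}, in which each vertex has at most $d'$
earlier neighbors, and a pool on $H$ that gives measure at most $\gamma\le1$ to each
independent set.
\item A positive integer $h$ such that $|N|+h+d'\le d$ always holds.
\end{itemize}
We append $m$ layers to $G$, with pools $T_1,\ldots,T_m$. A {\em pick} for the
$j$-th layer is made by choosing $i\in\{1,\ldots,m\}$ uniformly and then sampling a
vertex from $T_i$ if $i<j$; the pick is empty if $i\ge j$. Consider the experiment
that independently samples $\xi$ and $h$ picks. For each possible outcome, we add a
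new copy of $H$ to the $j$-th layer and give its vertices the label $\xi$. If $N$
and the picked vertices together form an independent set, we join the copy
completely to this set. Otherwise, we join it completely to $N$. To sample from
$T_j$, we run the experiment and sample from the pool of the corresponding copy of
$H$.

The new vertices form a {\em tower}, and the pool of the tower is
$T=(T_1+\cdots+T_m)/m$. Each vertex still has at most $d$ earlier neighbors. Since
each copy of $H$ is attached to an independent set, every new clique is larger than
the clique number of $H$ by at most one. The label of a vertex sampled from $T$ is
distributed as $\xi$ and is independent of its layer. Hence, no vertex has
probability more than $1/m$ in $T$, and this stays true when we condition on any
information about the label.

\begin{lemma}
\label{lm-tower}
Let $I$ be an independent set of the extended graph and let
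$\beta=\Pr[N\cap I=\emptyset]$. Then
$$T(I)\le\frac{(\ln(\beta\gamma d))_+}{h}+\frac2d\;.$$
\end{lemma}

\begin{proof}
A pick is equal to a given vertex with probability at most $1/m$, and each vertex
has at most $d$ earlier neighbors. So two given picks are adjacent with probability
at most $2d/m$. All vertices of $N$ precede the picked vertices, so a given pick has
a neighbor in $N$ with probability at most $d^2/m$. Consequently, $N$ and the picks
fail to form an independent set with probability at most $2d^3/m=2/d^3$.

Let $\sigma_j=(T_1(I)+\cdots+T_j(I))/m$. A pick for the $j$-th layer belongs to $I$
with probability $\sigma_{j-1}$. A copy of $H$ can meet $I$ only if the set to which
it is joined avoids $I$. Therefore,
$$T_j(I)\le\beta\gamma(1-\sigma_{j-1})^h+2/d^3\;.$$
Put $\tau=(\ln(\beta\gamma d))_+/h$. If $\sigma_{j-1}\ge\tau$, then
$T_j(I)\le1/d+2/d^3$. The sequence $\sigma_j$ starts at zero and grows by at most
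$1/m$ in each step, so the first of its terms that is at least $\tau$, if there is
one, is at most $\tau+1/m$. We conclude that
$T(I)=\sigma_m\le\tau+1/m+1/d+2/d^3\le\tau+2/d$.
\end{proof}

\subsection{Graphs without large cliques}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
We may assume that $\eps\le1$. Let $s=r-2$ and $\ell_j=\ln^{(j)}d$, and assume that
$\ell_s$ is large in terms of $\eps$. Set $d_s=d$ and
$d_{j-1}=\lceil d_j/\ell_j\rceil$ for $j=s,\ldots,2$. Since
$\ell_{j-1}\ge\ell_j^2$, we have $\ell_2\cdots\ell_s\le\ell_1$. So
$d_j\ge d/\ell_1\ge\ell_j$ for $1\le j\le s$.

For $j=1,\ldots,s$, we construct a $d_j$-degenerate graph $H_j$ with clique number
at most $j+1$ and with a pool that gives measure at most $(1+\eps)\ell_j/d_j$ to each
independent set. The graph $H_j$ is a tower over the empty graph, built with $d_j$
in place of $d$ and with $N=\emptyset$.

For $H_1$, the cell is a single vertex and $h=d_1$. Lemma~\ref{lm-tower} gives the
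bound $(\ell_1+2)/d_1$, which suffices. For $j\ge2$, the cell is $H_{j-1}$ and
$h=d_j-d_{j-1}\ge(1-2/\ell_j)d_j$. We can take $\gamma$ with
$\gamma d_j\le2\ell_{j-1}d_j/d_{j-1}\le2\ell_{j-1}\ell_j$, and
Lemma~\ref{lm-tower} gives the bound
$$\frac1{d_j}\left(\frac{\ell_j+\ln(2\ell_j)}{1-2/\ell_j}+2\right)
\le\frac{(1+\eps)\ell_j}{d_j}\;.$$
The graph $H_s$ has the required properties.
\end{proof}

\subsection{Triangle-free graphs}

The idea behind Theorem~\ref{thm-triangle} is the following. If the conjectured
bound held, Lemma~\ref{lm-tower} would be nearly tight for several towers, and this
would determine how they meet a random independent set $I$. Take a set $y$ that
avoids $I$ with probability $1/2$. The vertices joined to $y$ have twice the average
density in $I$ when $y$ avoids $I$. A tower attached to them is pushed to the
complementary event, and a tower attached to that tower is pushed back. The last
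tower behaves like the neighbors of $y$, but it is not adjacent to $y$. So we may
join a new vertex to both, and such a vertex is blocked too often.

\begin{proof}[Proof of Theorem~\ref{thm-triangle}]
Suppose that the theorem is false. Then there is an infinite sequence of values of
$d$ and numbers $\delta=\delta(d)\to0$ such that $f_3(d)\le1/((1-\delta)p)$, where
$p=\ln d/d$. We may assume that $\delta\ge2/\ln d$. All limits are taken along this
sequence. Put
$$k=\left\lceil\frac{\ln2}{p}\right\rceil,\qquad
b=\left\lfloor\frac{(1-\sqrt\delta)d}{k}\right\rfloor\qquad\mbox{and}\qquad
b'=\left\lfloor\frac{3d}{8k}\right\rfloor\;.$$
Note that $kp\to\ln2$, $b=(1+o(1))\log_2d$ and $b'=(3/8+o(1))\log_2d$.

We build a graph by appending towers whose cell is a single vertex. All samples in
the following description are independent.
\begin{enumerate}
\item Start with $bk$ towers with $N=\emptyset$ and $h=d$. Denote their pools by
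$P_{i,l}$, where $1\le i\le b$ and $1\le l\le k$. Let $Y_i$ be the random set formed
by one sample from each of $P_{i,1},\ldots,P_{i,k}$.
\item Add a tower with the label $(Y_1,\ldots,Y_b)$, with $N=Y_1\cup\cdots\cup Y_b$
and with $h=h_0=d-bk$. Let $U$ be its pool. For each $i$ and each possible value $y$
of $Y_i$, let $U_{i,y}$ be the pool $U$ conditioned on the $i$-th entry of the label
being $y$.
\item For each pair $(i,y)$, add $\lfloor d/2\rfloor$ towers with
$h=\lceil d/2\rceil$, where $N$ consists of $\lfloor d/2\rfloor$ samples from
$U_{i,y}$. Let $V_{i,y}$ be the average of their pools.
\item For each pair $(i,y)$, add $k$ towers with $h=\lceil d/2\rceil$, where $N$
consists of one sample from each tower added for $(i,y)$ in Step~3. Let $Z_{i,y}$ be
the average of their pools.
\item Add a tower with $h=\lfloor d/4\rfloor$ and $N=N_1\cup\cdots\cup N_{b'}$. Here,
$N_i$ consists of $Y_i$ and of one sample from each of the $k$ towers added for
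$(i,Y_i)$ in Step~4. Let $X$ be its pool.
\end{enumerate}

We check that these towers are well defined. In each step, $|N|+h\le d$, and $N$
consists of at most $d$ samples, each equal to a given vertex with probability at
most $1/m$. In Steps 2, 4 and 5, the vertices of $N$ lie in distinct towers with no
edges between them; in particular, no vertex added in Step~4 is adjacent to a vertex
added in Step~1. In Step~3, all vertices of $N$ are adjacent to the vertices of $y$,
and the graph built so far is triangle-free. Hence, $N$ is always independent, and
the final graph is triangle-free and $d$-degenerate.

By our assumption, this graph has a random independent set $I$ that contains each
vertex with probability at least $(1-\delta)p$. For a pool $T$, let
$\rho(T)=T(I)/p$. Every pool satisfies
\begin{equation}
\label{eq-mean}
\Ex\rho(T)\ge1-\delta\;.
\end{equation}
If $T$ is the pool of one of the towers, and $\beta$ is the probability that its set
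$N$ avoids $I$ (given $I$), then Lemma~\ref{lm-tower} says that
\begin{equation}
\label{eq-load}
\beta\le d^{-\lambda}\qquad\mbox{implies}\qquad
\rho(T)\le\frac dh(1-\lambda)_++\delta\;.
\end{equation}

Let $a_i=\Pr[Y_i\cap I=\emptyset\mid I]$, let $\beta_U=a_1\cdots a_b$, and let
$$\Delta=\frac1d\sum_{i,l}\bigl(1-\rho(P_{i,l})\bigr)_+\;.$$

\begin{claim}
\label{cl-1}
We have $\Ex\Delta\le2\delta$ and $\beta_U\le d^{-1+h_0/d+\Delta}$. Moreover,
$\rho(U)\to1$ in probability, and $a_i\to1/2$ in probability uniformly in $i$.
\end{claim}

By (\ref{eq-load}), we always have $\rho(P_{i,l})\le1+\delta$. Together with
(\ref{eq-mean}), this gives $\Ex(1-\rho(P_{i,l}))_+\le2\delta$ and
$\Ex|1-\rho(P_{i,l})|\le3\delta$. The bound on $\Ex\Delta$ follows. So does the
statement on $a_i$, because $a_i=\prod_l(1-p\rho(P_{i,l}))$ and $kp\to\ln2$. Next,
$$\beta_U\le\exp\Bigl(-p\sum_{i,l}\rho(P_{i,l})\Bigr)\le\exp\bigl(-p(bk-d\Delta)\bigr)
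=d^{-1+h_0/d+\Delta}\;.$$
Since $h_0\ge\sqrt\delta\,d$, we get $\rho(U)\le1+\Delta/\sqrt\delta+\delta$ from
(\ref{eq-load}). Hence, $\Ex(\rho(U)-1)_+\to0$, and (\ref{eq-mean}) implies that
$\Ex|\rho(U)-1|\to0$.

\bigskip

For the next two claims, choose $i\in\{1,\ldots,b\}$ uniformly and choose $y$ with
the distribution of $Y_i$, independently of $I$. Let $F$ be the event that
$y\cap I=\emptyset$. Claim~\ref{cl-1} gives $\Pr[F]\to1/2$.

\begin{claim}
\label{cl-2}
The difference $\rho(U_{i,y})-2\cdot\one_F$ tends to zero in probability.
\end{claim}

Fix $I$ with $\rho(U)\ge1/\ln d$; this holds with probability $1-o(1)$. Let $\nu$ be
the distribution of the label of a vertex sampled from $U$, conditioned on this
vertex being in $I$. Let $\pi$ be the distribution of $(Y_1,\ldots,Y_b)$ conditioned
on all these sets avoiding $I$. Denote the marginals of the two distributions by
$\nu_j$ and $\pi_j$. A vertex of this tower is adjacent to all vertices in its label,
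so the support of $\nu$ is contained in that of $\pi$. On the support of $\pi$, we have
$$\frac{\nu}{\pi}\le\frac{\beta_U}{U(I)}=\frac{\beta_Ud}{\rho(U)\ln d}
\le d^{\,h_0/d+\Delta}\;.$$
We use two standard facts on the relative entropy $\mathrm{KL}$, see~\cite{bib-ct}.
Since $\pi$ is a product measure,
$\sum_j\mathrm{KL}(\nu_j\|\pi_j)\le\mathrm{KL}(\nu\|\pi)$. By Pinsker's inequality,
$\|\nu_j-\pi_j\|_1^2\le2\,\mathrm{KL}(\nu_j\|\pi_j)$. Therefore,
$$\frac1b\sum_{j=1}^b\|\nu_j-\pi_j\|_1\le
\left(\frac{2(h_0/d+\Delta)\ln d}{b}\right)^{1/2}\;.$$
The right side tends to zero in probability, as $h_0\le\sqrt\delta\,d+k=o(d)$ and
$b=\Theta(\ln d)$. With respect to the distribution of $Y_i$, the densities of
$\nu_i$ and $\pi_i$ are $\rho(U_{i,y})/\rho(U)$ and $\one_F/a_i$. So the left side is
the expectation of
$$\left|\frac{\rho(U_{i,y})}{\rho(U)}-\frac{\one_F}{a_i}\right|$$
over $i$ and $y$. The claim now follows from Claim~\ref{cl-1}.

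\begin{claim}
\label{cl-3}
We have $\Ex\,|\rho(Z_{i,y})-2\cdot\one_F|\to0$.
\end{claim}

Let $(S,S')$ be either of the pairs $(\rho(U_{i,y}),\rho(V_{i,y}))$ and
$(\rho(V_{i,y}),\rho(Z_{i,y}))$. Each of the towers averaged in $S'$ has
$\beta\le\exp(-\lfloor d/2\rfloor pS)$. Hence, (\ref{eq-load}) and (\ref{eq-mean})
give
$$0\le S'\le2\Bigl(1-\frac{\lfloor d/2\rfloor}{d}S\Bigr)_++\delta
\qquad\mbox{and}\qquad\Ex S'\ge1-\delta\;.$$
Suppose that $S-2\cdot\one_Q\to0$ in probability for an event $Q$ with
$\Pr[Q]\to1/2$. Then $S'\le2(1-\one_Q)+\zeta$ for a non-negative random variable
$\zeta$ that is at most $3$ and tends to zero in probability. The variable
$2(1-\one_Q)+\zeta-S'$ is non-negative and its expectation is $o(1)$. It follows that
$\Ex\,|S'-2(1-\one_Q)|\to0$.

By Claim~\ref{cl-2}, we can apply this to the first pair with $Q=F$. We can then apply
it to the second pair with $Q$ being the complement of $F$, which proves the claim.

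\bigskip

It remains to examine the last tower. For $1\le j\le b'$, let
$\beta_j=\Pr[N_j\cap I=\emptyset\mid I]$. Given $I$ and $Y_j=y$, the $k$ further
samples in $N_j$ avoid $I$ with probability at most
$\exp(-kp\rho(Z_{j,y}))\le2^{-\rho(Z_{j,y})}$. The function $2^{-x}$ is $1$-Lipschitz
for $x\ge0$, and so
$$\beta_j\le\frac{a_j}{4}+
\Ex\bigl[\,|\rho(Z_{i,y})-2\cdot\one_F|\;\big|\;I,\,i=j\,\bigr]\;.$$
Since $b'\ge b/3$ for large $d$, Claims~\ref{cl-1} and~\ref{cl-3} imply that the
average of $\beta_1,\ldots,\beta_{b'}$ is at most $1/7$ with probability $1-o(1)$.
The sets $N_j$ are sampled independently. When the average is at most $1/7$, the
inequality between the arithmetic and geometric means shows that the last tower has
$$\beta=\beta_1\cdots\beta_{b'}\le7^{-b'}\le1/d\;,$$
where we used $7^3>2^8$. In this case, $\rho(X)\le\delta$ by (\ref{eq-load}). In any
case, (\ref{eq-load}) gives $\rho(X)\le6$. Hence, $\Ex\rho(X)\to0$, which contradicts
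(\ref{eq-mean}).
\end{proof}

\section{Conclusion}

We have determined the order of magnitude of $f_r(d)$, but not the leading constant.
For $r=3$, we know that $f_3(d)\ln d/d$ eventually lies between some $c>1$ and
$4+o(1)$, and we have not tried to extract a numerical value of $c$ from the proof.
We do not know whether the optimal constant depends on $r$.

One may also let the clique number grow with $d$ and ask when the greedy bound becomes
tight up to a constant factor. Theorems~\ref{thm-upper} and~\ref{thm-lower} are uniform
in $r$, so they answer this question up to an additive constant. Let $\ln^*x$ be the
least $j$ such that $\ln^{(j)}x\le1$.

\begin{theorem}
For every $\delta>0$, there exists $C$ such that every $d$-degenerate graph with
fractional chromatic number at least $\delta d$ has a clique of size at least
$\ln^*d-C$. Conversely, there exists $\delta>0$ such that for all large $d$, some
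$d$-degenerate graph with clique number at most $\ln^*d$ has fractional chromatic
number at least $\delta d$.
\end{theorem}

\begin{proof}
Let $t_0\ge2$ be valid for both Theorems~\ref{thm-upper} and~\ref{thm-lower} with
$\eps=1/2$. For $t\ge t_0$ and $d\ge e^t$, let $s\ge1$ be the largest integer with
$\ln^{(s)}d\ge t$. Then $\ln^{(s)}d<e^t$ and $s+1\le\ln^*d\le s+1+\ln^*t$.

For the first part, take $t=\max\{t_0,5/\delta\}$. The values $d<e^t$ are covered by
enlarging $C$. By Theorem~\ref{thm-upper}, a $K_{s+2}$-free $d$-degenerate graph has
fractional chromatic number at most $4.5d/t<\delta d$. So the given graph has a clique
of size $s+2\ge\ln^*d-\ln^*t$.

For the second part, take $t=t_0$. Theorem~\ref{thm-lower} provides a $d$-degenerate
graph with clique number at most $s+1\le\ln^*d$ and with fractional chromatic number at
least $d/(2e^{t_0})$.
\end{proof}

\end{document}
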